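\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\defn}[1]{{\bf #1}}
\newcommand{\dl}{\boldsymbol\delta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\tri}{\mathfrak t}
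\newcommand{\mon}{\operatorname{mon}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Elekes-Szabó in distal structures via iterated commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Elekes-Szabó theorem for all distal structures of finite VC-density, a class which includes the o-minimal structures and the $p$-adic fields. A definable ternary relation in which any two co-ordinates determine the third either admits a power saving on finite grids or contains, in an elementary extension, the addition table of an infinite abelian group. There is no assumption of stability, dimension one, or general position. In the asymmetric problem, we show that an analytic family of maps definable in an o-minimal structure expands sets in weak general position, unless it somewhere generates a nilpotent Lie algebra. We also prove a product theorem for groups definable in distal or linearly ordered NIP structures. All three results come from one combinatorial statement about iterated commutators, and use neither incidence bounds nor the group configuration theorem.
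\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Call a ternary relation $Q$ \defn{Latin} if any two co-ordinates of an element of $Q$ determine the third. Say that $Q$ \defn{admits a power saving} if there are $c,\eta>0$ such that
\[|Q\cap(A\times B\times C)|\le cn^{2-\eta}\quad\text{whenever }|A|,|B|,|C|\le n.\]
The graph of addition in an infinite abelian group is Latin and admits no power saving. For algebraic surfaces, groups are the only obstruction:

\begin{fact}[Elekes-Szabó \cite{ES}]
An irreducible surface in $\mathbb C^3$ which projects dominantly to each co-ordinate plane either admits a power saving or is in co-ordinatewise correspondence with the graph of addition in a $1$-dimensional algebraic group.
\end{fact}

Beginning with Hrushovski \cite{Hr}, model theorists have looked for the natural generality of this theorem. For complex varieties of higher dimension, it holds for sets in general position \cite{ES,BB}. Chernikov, Peterzil and Starchenko \cite{CPS} proved it for sets in general position in stable structures with a distal expansion, and for subsets of the line in o-minimal structures. These proofs have two steps: distality gives an incidence bound, and the incidence bound gives a group configuration. The first step is very general. The second needs a theory of dimension, and this is where stability, one-dimensionality and general position come in.

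Our main result does without all three. Its hypotheses are recalled in \S\ref{s:prelim}. They hold in o-minimal and weakly o-minimal structures, in Presburger arithmetic, and in $\Q_p$ and its expansion by restricted analytic functions.

\begin{theorem}\label{t:main}
Let $M$ be a distal structure of finite VC-density, and let $Q\subseteq M^{m_1}\times M^{m_2}\times M^{m_3}$ be definable and Latin. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item $Q$ admits a power saving.
\item There are an elementary extension $M^*$, an infinite abelian group $\Gamma$, and injections $\alpha_i:\Gamma\to(M^*)^{m_i}$ such that $Q(\alpha_1(g),\alpha_2(h),\alpha_3(g+h))$ holds for all $g,h\in\Gamma$.
\end{enumerate}
\end{theorem}

If $M$ is linearly ordered, it is enough that two co-ordinates determine the third up to boundedly many choices. Indeed, sorting the triples by their positions in their three fibres divides such a relation into finitely many Latin ones. Unlike the results quoted above, we make no definability claim about $\Gamma$.

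We next consider the asymmetric problem of Bays and Zou \cite{BZ}, in which a small set $B$ of maps acts on a large set $A$. For complex algebraic families, and $A$ in general position, they show that non-expansion comes from a commutative algebraic group. They ask whether a nilpotent group is responsible when $A$ and $B$ are only in \emph{weak} general position, as was shown in \cite{BDZ} for the multiplication of an algebraic group. We prove an o-minimal statement of this kind.

Let $\Omega\subseteq\R^d\times\R^m$ be open, and let $F:\Omega\to\R^d$ be analytic with $\partial_xF(x,t)$ everywhere invertible. Consider the vector fields
\[X_{t,i}(x):=(\partial_xF(x,t))^{-1}\partial_{t_i}F(x,t),\qquad 1\le i\le m.\]
Say that $F$ is \defn{nilpotent} on a non-empty open box $U\times T\subseteq\Omega$ if the $X_{t,i}$ with $t\in T$ generate a nilpotent Lie algebra of vector fields on $U$. Near a point where this Lie algebra spans the tangent space, we then have $F(x,t)=\psi(\phi(t)*x)$ for a local action $*$ of a nilpotent Lie group (Lemma~\ref{l:lie}).

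\begin{theorem}\label{t:nil}
Suppose that $F$ is definable in an o-minimal expansion of the real field and is not nilpotent on any box. For every $\eps\in(0,1)$ there are $c,\eta>0$, and definable families $\mathcal Z$ and $\mathcal Z'$ of nowhere dense subsets of $\R^d$ and $\R^m$, with the following property. Let $A,C\subseteq\R^d$ and $B\subseteq\R^m$ satisfy
\begin{enumerate}[(i)]
\item $|A|,|C|\le n$ and $n^\eps\le|B|\le n^{1/\eps}$;
\item $|A\cap Z|\le n^{1-\eps}$ and $|B\cap Z'|\le n^{-\eps}|B|$ for all $Z\in\mathcal Z$ and $Z'\in\mathcal Z'$.
\end{enumerate}
Then $|\{(a,b)\in\Omega\cap(A\times B):F(a,b)\in C\}|\le cn^{1-\eta}|B|$.
\end{theorem}

For $d=m=1$ this gives an asymmetric Elekes-Rónyai theorem for definable analytic functions (Corollary~\ref{c:ER}).

When a group is given in advance, less is needed of the structure.

\begin{theorem}\label{t:groups}
Let $M$ be distal, or NIP with a definable linear order. Fix a definable family of groups in $M$. There is $c_0$ such that for every $\eps\in(0,1)$ there is $c$ with the following property. Let $G$ be in the family, and let $A\subseteq G$ be finite, with $1\in A=A^{-1}$ and $|A^3|\le K|A|$. Then there are a nilpotent subgroup $N\le G$ of class at most $c_0/\eps$ and $g\in G$ such that
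\[|A\cap Ng|\ge\frac{|A|^{1-\eps}}{cK^c}.\]
\end{theorem}

The order need not be related in any way to the group law. For complex linear groups, the theorem holds without the loss of $|A|^\eps$, by \cite{BGT,PS}. In our generality this loss is unavoidable, and the bound on the class has the right order (Remark~\ref{r:sharp}).

The proofs imitate the classical proof of Jordan's theorem, in which commutators of matrices near the identity are nearer still, and so are eventually trivial. Breuillard and Green \cite{BG} used this for approximate subgroups of unitary groups. We have no metric, and we replace it as follows. An order, or distality, lets us locate a point of an $n$-element set by asking $O(\log n)$ definable questions. Bounded VC-dimension lets us choose pairs of parameters, at a small polynomial cost, which any given definable question is unlikely to tell apart. Call a map \emph{small} if it usually preserves the answers to the first few questions. Each difference along such a pair of parameters then preserves a further fixed proportion of the answers, so after boundedly many differences we reach the identity. The Cauchy-Schwarz inequality shows that the resulting commutator is often defined. In Theorem~\ref{t:main}, the group comes from the last commutator which is not trivial.

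\subsection{Structure of the paper}
\S\ref{s:prelim} extracts what we need from the model-theoretic hypotheses, and \S\ref{s:diff} proves the combinatorial statement, Theorem~\ref{t:diff}. In \S\ref{s:groups} we deduce Theorem~\ref{t:groups}. \S\ref{s:tri} moves to an ultrapower and applies Theorem~\ref{t:diff} to an arbitrary non-expanding family. \S\ref{s:main} and \S\ref{s:nil}, which are independent of each other, prove Theorems~\ref{t:main} and~\ref{t:nil}.

\section{Preliminaries}\label{s:prelim}
\subsection{Tameness}
Logarithms are to base $2$. A family $\cF$ of subsets of a set $X$ has \defn{exponent} $v\ge1$ if there is $c\ge1$ such that any $r\ge1$ members of $\cF$ cut $X$ into at most $cr^v$ non-empty atoms. By the Sauer-Shelah lemma, a structure $M$ is NIP if and only if every definable family has an exponent. It has \defn{finite VC-density} if the exponent of a definable family of subsets of $M^m$ can be taken to depend only on $m$. For the examples in the introduction, see \cite{ADHMS} for VC-density and \cite{Si,CS} for distality.

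Distal structures are NIP. Beyond this, we use only the following.

\begin{fact}[Chernikov-Starchenko {\cite[Theorem~5.8]{CS}}]\label{f:reg}
Let $M$ be distal and let $\phi(x_1,x_2;z)$ be a formula. There are $c$ and definable families $\Psi_1,\Psi_2$ with the following property. For every parameter $e$, all finite $X_i\subseteq M^{|x_i|}$, and every $0<\rho\le\frac12$, each $M^{|x_i|}$ has a partition into at most $\rho^{-c}$ members of $\Psi_i$, such that all but at most $\rho|X_1||X_2|$ elements of $X_1\times X_2$ lie in a product of two parts on which the truth value of $\phi(x_1,x_2;e)$ is constant.
\end{fact}

\subsection{Splitting finite sets}
\begin{definition}
A family $\cW$ of subsets of $X$ \defn{splits with ratio} $\theta>0$ if for every finite $S\subseteq X$ with $|S|\ge2$ there is $W\in\cW$ such that $\theta|S|\le|S\cap W|\le(1-\theta)|S|$.
\end{definition}

\begin{lemma}\label{l:split}
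If $M$ is distal or has a definable linear order, then for every $m$ some definable family of subsets of $M^m$ splits with some ratio.
\end{lemma}
\begin{proof}
In the ordered case, lexicographic initial segments split with ratio $\frac13$.

In the distal case, apply Fact~\ref{f:reg} to equality, with $X_1=X_2=S$ and $\rho=\frac15$. The common refinement of the two partitions has boundedly many parts $P_1\cap P_2$. If such a part contains two points of $S$, then equality is not constant on $P_1\times P_2$, so $|S\cap P_1\cap P_2|^2\le|S|^2/5$. Thus every part contains at most half of $S$, and we take a part containing the most points of $S$.
\end{proof}

\subsection{Fine partitions}
A random partition $\cC$ of a finite set $B$ determines a random pair $(t,t')$: choose $t\in B$ uniformly and independently of $\cC$, and choose $t'$ uniformly in the part containing $t$. Each of $t,t'$ is uniform in $B$. Given $\cC$ and the part, they are independent and uniform in that part.

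\begin{definition}
A set \defn{separates} $t$ and $t'$ if it contains exactly one of them. We say that $\cC$ is \defn{$\rho$-fine} for a family $\cF$ if each $F\in\cF$ separates $t$ and $t'$ with probability at most $\rho$.
\end{definition}

The next lemma is a weak form of the packing and low crossing theorems of \cite{Ha,CW}. We give a short proof by conditioning, in the manner of \cite{RT}.

\begin{lemma}\label{l:fine}
Let $\cF$ be a family of subsets of $X$ with exponent $v$, let $\kappa>0$, and let $n$ be large in terms of $\cF$ and $\kappa$. For every non-empty finite $B\subseteq X$ there is a random sequence of at most $n^\kappa$ members of $\cF$ which cuts $B$ into at most $n^\kappa$ parts, and such that this partition is $n^{-\kappa/(2v)}$-fine for $\cF$.
\end{lemma}
\begin{proof}
Let $r:=\lfloor(n^\kappa/c)^{1/v}\rfloor$, so that any $r$ members of $\cF$ have at most $n^\kappa$ atoms. Only the finitely many traces on $B$ matter. By the minimax theorem, it therefore suffices to bound the probability of separation when $F$ is drawn from a given distribution $\pi$ on $\cF$, allowing the partition to depend on $\pi$.

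Draw $F_1,\dots,F_{r+1}$ independently from $\pi$, and use the atoms of $F_1,\dots,F_r$. Let $\xi_i:=1_{F_i}(t)$, and consider the Shannon entropies
\[H_i:=H(\xi_{i+1}\mid\xi_1,\dots,\xi_i,F_1,\dots,F_{r+1}).\]
They are non-increasing, by exchangeability, and $\sum_{i<r}H_i\le\kappa\log n$ by the chain rule. So $H_r\le\kappa(\log n)/r$. If $F_{r+1}$ has density $p$ in the part containing $t$, it separates $t$ and $t'$ with probability $2p(1-p)$, which is at most the binary entropy of $p$. Hence the probability of separation is at most $H_r\le n^{-\kappa/(2v)}$.
\end{proof}

\section{Iterated differences}\label{s:diff}
For a function $f$ from $B$ to the partial injections of a set, define
\[\Delta f(t,t'):=f(t')\circ f(t)^{-1}.\]
Let $f_0(t_1,\dots,t_s;u)$ be a family of partial injections of a non-empty finite set $A\subseteq X$, with $t_j\in B$ and with $u$ ranging over a finite set. Let $f_j$ be obtained from $f_{j-1}$ by applying $\Delta$ in the variable $t_j$. Thus $f_j$ depends on $t_1,t_1',\dots,t_j,t_j'$, on $t_{j+1},\dots,t_s$, and on $u$.

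Let $\cW$ be a family of subsets of $X$. Say that a family $\cF$ \defn{controls} $f_0$ if the following holds for each $j$, each $a\in A$, each $W\in\cW$, and each choice of the arguments of $f_{j-1}$ other than $t_j$: there is $F\in\cF$ such that, whenever $f_{j-1}(a)$ is defined,
\[f_{j-1}(a)\in W\iff t_j\in F.\]

\begin{theorem}\label{t:diff}
Suppose that $\cW$ splits with ratio $\theta$ and that $\cF$ controls $f_0$. Let $\ell$ be a positive integer with $\theta\ell s\ge\log|A|$. Choose $a$, $u$, and the pairs $(t_j,t_j')$ independently, with $a$ uniform in $A$ and with each pair coming from a random partition of $B$ which is $\rho$-fine for $\cF$. Then
\begin{enumerate}[(i)]
\item $\Prob(f_s(a)\text{ is defined})\ge\Prob(f_0(a)\text{ is defined})^{2^s}$;
\item $\Prob(f_s(a)\text{ is defined and }f_s(a)\ne a)\le2^{s+\ell}\rho$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $j$, and write $\phi(t)$ for $f_{j-1}$ with $t$ in place of $t_j$. The graph of $f_j$ consists of the pairs
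\begin{equation}\label{e:graph}
(\phi(t_j)a,\ \phi(t_j')a),
\end{equation}
each occurring once, as $a$ ranges over the points of $A$ at which both maps are defined.

(i) Condition on $a$, on the other arguments, and on the part containing $t_j$. Then the events that $\phi(t_j)a$ and $\phi(t_j')a$ are defined are independent and equally likely. By \eqref{e:graph} and Cauchy-Schwarz,
\[\Prob(f_j(a)\text{ is defined})\ge\Prob(f_{j-1}(a)\text{ is defined})^2.\]

(ii) Start with $\cP_0:=\{A\}$. In one round, split every non-singleton cell using a member of $\cW$. Let $\cP_j$ be the partition after $j\ell$ rounds. At most $2^\ell$ members of $\cW$ are used to divide a given cell of $\cP_{j-1}$ into cells of $\cP_j$. Since $(1-\theta)^{\ell s}|A|\le1$, the cells of $\cP_s$ are singletons.

Let $e_j$ be the probability that $f_j(a)$ is defined and lies outside the $\cP_j$-cell of $a$, so that $e_0=0$. By \eqref{e:graph}, $e_j$ is also the probability that $\phi(t_j)a$ and $\phi(t_j')a$ are defined and lie in different $\cP_j$-cells. With probability at most $2e_{j-1}$, one of them lies outside the $\cP_{j-1}$-cell of $a$. Otherwise they are separated by one of the at most $2^\ell$ sets $W$ used inside that cell. The corresponding $F\in\cF$ then separates $t_j$ and $t_j'$. These sets $F$ depend only on $a$ and the other arguments, and so are independent of $(t_j,t_j')$. Therefore
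\[e_j\le2e_{j-1}+2^\ell\rho,\]
and $e_s\le2^{s+\ell}\rho$.
\end{proof}

\subsection{Commutator words}\label{ss:words}
We will always use the same $f_0$. Given a family of partial injections $\gamma_t$, put
\[h_j:=\gamma_{u_j}^{-1}\gamma_{t_j},\qquad w_j:=h_j\cdots h_s,\qquad f_0:=w_2^{-1}h_1w_2,\]
with $u=(u_1,\dots,u_s)$ and $w_{s+1}$ the identity. Define words recursively by
\begin{equation}\label{e:words}
\begin{aligned}
c_1(t)&:=\gamma_{u_1}^{-1}\gamma_t,& k_j&:=c_j(t_j')\,c_j(t_j)^{-1}&&(j\ge1),\\
q_j&:=\gamma_{u_j}k_{j-1}\gamma_{u_j}^{-1},\qquad& c_j(t)&:=\gamma_t^{-1}q_j\gamma_t&&(j\ge2).
\end{aligned}
\end{equation}
By induction, the word $f_j$ is obtained from $w_{j+1}^{-1}k_jw_{j+1}$ by inserting subwords of the form $ww^{-1}$. In particular, \emph{$f_s$ is a restriction of $k_s$}.

\section{Approximate subgroups}\label{s:groups}
In this section $[k,y]:=y^{-1}kyk^{-1}$, with $[z_1]:=z_1$ and $[z_1,\dots,z_j]:=[[z_1,\dots,z_{j-1}],z_j]$. We first show that a commutator law which holds with high probability holds exactly on a subgroup. We use the Baldwin-Saxl condition \cite{BS}: for a definable family of subgroups in a NIP structure, there is $b$ such that any finite intersection of members is an intersection of at most $b$ of those members.

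\begin{lemma}\label{l:probnil}
Let $M$ be NIP, and fix $s\ge1$, $\beta>0$, and a definable family of chains of groups $Z\trianglelefteq H\le G$. There is $\rho>0$ such that the following holds for every chain in the family. Let $z_1,\dots,z_s$ be independent copies of a finitely supported random element $z\in G$. Suppose that with probability at least $1-\rho$, all the $z_i$ lie in $H$ and $[z_1,\dots,z_s]\in Z$. Then there is a subgroup $Z\le N\le H$ such that $N/Z$ is nilpotent of class less than $s$ and $\Prob(z\in N)\ge1-\beta$.
\end{lemma}
\begin{proof}
We use induction on $s$, for all families at once. For $s=1$, take $N=Z$.

Let $s>1$. For $k\in H$, let $C_k:=\{y\in H:[k,y]\in Z\}$, a subgroup containing $Z$. Call $k$ good if $\Prob(z\in C_k)\ge1-\sqrt\rho$. By Markov's inequality, with probability at least $1-\sqrt\rho$ the elements $z_1,\dots,z_{s-1}$ lie in $H$ and their commutator is good.

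Let $H'$ be the intersection of the $C_k$ over the finitely many good values $k$ of this commutator. By Baldwin-Saxl, $\Prob(z\in H')\ge1-b\sqrt\rho$, and $H'$ belongs to a fixed definable family. So does the preimage $Z'$ of the centre of $H'/Z$. If $z_1,\dots,z_{s-1}\in H'$ and their commutator is good, then it lies in $Z'$. This has probability at least $1-(sb+1)\sqrt\rho$. For small $\rho$, the inductive hypothesis applied to $Z'\trianglelefteq H'$ gives $N$ with $\Prob(z\in N)\ge1-\beta$ and $N/Z'$ of class less than $s-1$. Since $Z'/Z$ is central in $N/Z$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
Let $\cW$ and $\theta$ be given by Lemma~\ref{l:split}. Let $\cF$ be a definable family containing all the sets
\[\{t\in G:g_1tg_2\in W\},\qquad\{t\in G:g_1t^{-1}g_2tg_3\in W\},\]
for $G$ in the given family, $g_i\in G$, and $W\in\cW$. Let $v$ be an exponent for $\cF$, and put $s:=\lceil8v/(\theta\eps)\rceil$ and $L:=8s2^s+1$. Write $n:=|A|$. By increasing $c$, we may assume that $n$ is large and that $K\le n^\eta$, for any fixed small $\eta>0$. Ruzsa's triangle inequality gives $|A^L|\le K^Ln\le n^2$.

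Let $\gamma_t$ be left multiplication by $t$. Take $B:=A$, with each pair $(t_j,t_j')$ coming from an independent copy of the random partition of Lemma~\ref{l:fine} for $\kappa=\eps$. Take the $u_j$ independent and uniform in $A^3$. We apply Theorem~\ref{t:diff} to the partial injections of $A^L$ induced by $f_0$, with $\ell:=\lceil\frac{\eps}{4v}\log n\rceil$. By \S\ref{ss:words}, $\cF$ controls this family. Since $f_0\in A^{8s}$, the map $f_s$ is defined at every point of $A$. So part (ii) gives
\begin{equation}\label{e:law}
\Prob(k_s\ne1)\le K^L2^{s+1}n^{-\eps/(4v)}.
\end{equation}

We now choose the $u_j$ so as to turn $k_s$ into a commutator of independent elements. With $y_j:=u_j^{-1}t_j't_j^{-1}u_j$, we have $k_1=y_1$ and $k_j=h_j^{-1}[k_{j-1},y_j]h_j$. Let $g_1,\dots,g_s$ be independent and uniform in $A$, and set
\[p_0=p_1:=1,\qquad p_j:=g_j^{-1}t_j\ \ (j\ge2),\qquad u_j:=g_jp_{j-1}\in A^3,\qquad z_j:=g_j^{-1}t_j't_j^{-1}g_j.\]
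Then $y_j=p_{j-1}^{-1}z_jp_{j-1}$, and $p_j=p_{j-1}h_j$ for $j\ge2$. By induction, $k_j=p_j^{-1}[z_1,\dots,z_j]p_j$. For fixed $t_1,\dots,t_s$, the map $(g_j)\mapsto(u_j)$ is injective. So this choice of $u$ has density at most $K^s$ with respect to the uniform one, and \eqref{e:law} gives
\[\Prob([z_1,\dots,z_s]\ne1)\le K^{L+s}2^{s+1}n^{-\eps/(4v)}.\]
This is as small as we wish. The $z_j$ are independent and identically distributed, so Lemma~\ref{l:probnil} gives a nilpotent subgroup of class less than $s$ which contains $z_1$ with probability at least $\frac12$. Some conjugate $N$ of it satisfies $\Prob(t_1'\in Nt_1)\ge\frac12$. The partitions have at most $n^\eps$ parts, and each part contributes at most $\max_g|A\cap Ng|/n$ to this probability. Hence $\max_g|A\cap Ng|\ge n^{1-\eps}/2$.
\end{proof}

\begin{remark}\label{r:sharp}
Distality passes to $M^{\rm eq}$ \cite{ACGZ}, so for a fixed odd prime $p$ the theorem applies to the family $G=A=\mathrm{SL}_2(\Z/p^k\Z)$, interpreted in $\Q_p$. A subgroup of index at most $p^m$ contains the congruence subgroup of level $p^{m+1}$, and so has class at least $k/(m+1)-1$. Thus a class of order $1/\eps$ is necessary.
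\end{remark}

\section{Triangles}\label{s:tri}
From now on, $M$ is a distal $\cL$-structure of finite VC-density. We may take $\cL$ countable, by passing to a sublanguage closed under the choice of $\Psi_1,\Psi_2$ in Fact~\ref{f:reg}.

\subsection{Setup}
Take a set-theoretic universe $V_\alpha$ containing $M$ and $\R$, equipped with a well-ordering and with constants for $M$ and its basic relations and functions. We work in a non-principal ultrapower of it over $\mathbb N$. This is $\aleph_1$-saturated and contains the ultrapower $M^*$ of $M$. Our finite statements transfer to internal hyperfinite sets.

Fix an infinite hyperinteger $n$. A \defn{base} is a countable subset $E$ of the ultrapower which contains $n$. The words ``$E$-definable'' and ``type'' refer to the full language. An \defn{$\cL(E)$-formula} is an $\cL$-formula with parameters from $E\cap M^*$.

For an internal set $X$, let $\dl(X)$ be the standard part of $\log|X|/\log n$, or $\infty$ if $X$ is not hyperfinite. For a type-definable set, take the infimum over its internal supersets. Let $\dl(a/E)$ be $\dl$ of the set of realisations of the type of $a$ over $E$. We use the standard properties of this dimension, for which see \cite{Hr} and \cite[\S2]{BZ}.

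\begin{fact}\label{f:delta}\mbox{}
\begin{enumerate}[(a)]
\item $\dl(ab/E)=\dl(a/Eb)+\dl(b/E)$ when these are finite.
\item A non-empty set $X$ which is type-definable over $E$ contains a point $a$ with $\dl(a/E)=\dl(X)$, and an internal subset $Y$ with $\dl(Y)=\dl(X)$.
\end{enumerate}
\end{fact}

We write $a\perp_Eb$, and say that $a$ and $b$ are \defn{independent}, if $\dl(ab/E)=\dl(a/E)+\dl(b/E)<\infty$. The notation $n^{o(1)}$ stands for $n$ raised to an infinitesimal power.

\subsection{Localisation}
For a tuple $a$ from $M^*$, let $\mon(a/E)$ be the set of tuples from $M^*$ which satisfy the same $\cL(E)$-formulas as $a$. Say that $a$ is \defn{local} over $E$ if, for all subtuples $a_1,a_2$ of $a$ with $a_1\perp_Ea_2$,
\[\mon(a_1a_2/E)=\mon(a_1/E)\times\mon(a_2/E).\]

\begin{lemma}\label{l:local}
If $\dl(a/E)<\infty$, there is a base $E'\supseteq E$ over which $a$ is local, and such that $\dl(a_1/E')=\dl(a_1/E)$ for every subtuple $a_1$ of $a$.
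\end{lemma}
\begin{proof}
By additivity, preserving $\dl(a/E)$ preserves the dimension of every subtuple. Let $a_1\perp_Ea_2$, and let $\phi(x_1,x_2)$ be an $\cL(E)$-formula true of $(a_1,a_2)$. By a countable iteration, it suffices to find a tuple $e$ with $\dl(a/Ee)=\dl(a/E)$ which defines sets $P_i\in\Psi_i$ such that $a_i\in P_i$ and $\phi$ holds on $P_1\times P_2$. Here $\Psi_i$ and $c$ are as in Fact~\ref{f:reg}.

Let $\zeta>0$ be rational. Choose $E$-definable sets $X_i\ni a_i$ with $\dl(X_i)<\dl(a_i/E)+\zeta/2$, and apply Fact~\ref{f:reg} with $\rho=n^{-\zeta}$. Using the well-ordering, choose the partitions and their parameters $E$-definably. The exceptional pairs form an $E$-definable set of dimension less than $\dl(a_1a_2/E)$. So $(a_1,a_2)$ lies in a product $P_1\times P_2$ on which $\phi$ holds. Its parameter $e$ has $\dl(e/E)\le2c\zeta$, whence
\[\dl(a/Ee)\ge\dl(a/E)-2c\zeta.\]
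A lower bound on $\dl(a/Ee)$ is a type-definable condition on $e$ over $Ea$, and the other requirements on $e$ are definable. Since $\zeta$ was arbitrary, saturation provides $e$.
\end{proof}

The following adapts the correspondence triangles of \cite{BZ}, dropping all the conditions which refer to algebraic dimension.

\begin{definition}
A \defn{triangle} over $E$ is a triple $\tri=(a,d,b)$ of finite dimension over $E$, together with an $\cL(E)$-definable family of partial injections $\gamma_t$, such that $b=\gamma_d(a)$, $a\perp_Ed$, and $b\perp_Ed$. It is \defn{proper} if $\dl(b/Ea)>0$, and \defn{local} if the tuple $adb$ is local over $E$.
\end{definition}

In any triangle, $\dl(a/E)=\dl(b/E)$. For a local triangle, put
\[U(\tri):=\mon(a/E),\qquad T(\tri):=\mon(d/E),\qquad V(\tri):=\mon(b/E).\]
By locality, each $\gamma_t$ with $t\in T(\tri)$ restricts to a bijection $U(\tri)\to V(\tri)$. So
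\[D(\tri):=\{\gamma_t\gamma_{t'}^{-1}|_{V(\tri)}:t,t'\in T(\tri)\}\]
is a set of permutations of $V(\tri)$, closed under inverses.

\begin{lemma}\label{l:infinite}
If $\tri$ is proper and local, then $D(\tri)y$ is infinite for every $y\in V(\tri)$.
\end{lemma}
\begin{proof}
Otherwise $\{\gamma_tx:t\in T(\tri)\}$ is finite for some $x\in U(\tri)$. By saturation, there are $k\in\mathbb N$ and an $\cL(E)$-definable $T_0\supseteq T(\tri)$ such that $|\{\gamma_tx:t\in T_0\}|\le k$. This also holds with $a$ in place of $x$, so $\dl(b/Ea)=0$.
\end{proof}

\subsection{Closed walks}\label{ss:closed}
Let $(a,d,b)$ be a triangle over $E$. By Fact~\ref{f:delta}(b), there is an internal set $R$ of realisations of its type with $\dl(R)=\dl(ad/E)$. Let $A,B,C$ be the three projections of $R$. They consist of realisations of the types of $a,d,b$, and $|R|\le\min(|A|,|C|)|B|$. Hence
\[\dl(A)=\dl(C)=\dl(a/E),\qquad\dl(B)=\dl(d/E).\]
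A word in the maps $\gamma_t^{\pm1}$, applied to a point, traces out a walk. We say that the walk \defn{stays in $R$} if it is defined and each step uses a triple $(x,t,\gamma_tx)\in R$. Let $v$ be an exponent for all definable families of subsets of $M^{|d|}$.

\begin{proposition}\label{p:closed}
For every rational $\kappa>0$ there are an integer $s\ge2$ and an $\cL$-definable family $\cF$ with the following property. Choose $a_*\in A$ and $u_1,\dots,u_s\in B$ uniformly, and choose each $(t_j,t_j')$ using an internal random partition $\cC_j$ of $B$ which is $n^{-\kappa/(2v)}$-fine for $\cF$, all independently. Let $\cG$ be the event that the walk of $k_s$ from $a_*$ stays in $R$ and ends at $a_*$. Then $\Prob(\cG)=n^{-o(1)}$.
\end{proposition}
\begin{proof}
Let $\cW$ be a definable family splitting $M^{|a|}$ with ratio $\theta$. Take $\ell:=\lceil\frac{\kappa}{4v}\log n\rceil$ and an integer $s\ge\max(2,4v(\dl(A)+1)/(\theta\kappa))$, so that $\theta\ell s\ge\log|A|$. Form $f_0$ as in \S\ref{ss:words}, using the restrictions of the $\gamma_t$ to $R$. Each $f_j$ is a restriction of a fixed word in the original maps, so some $\cL$-definable family $\cF$ controls $f_0$. This family depends on $s$, but $v$ does not. This is our only use of finite VC-density rather than NIP.

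By Theorem~\ref{t:diff}, and since $f_s$ is a restriction of $k_s$,
\[\Prob(\cG)\ge\Prob(f_0(a_*)\text{ is defined})^{2^s}-2^{s+1}n^{-\kappa/(4v)}.\]
It remains to show that $f_0(a_*)$ is defined with probability $n^{-o(1)}$.

Let $N:=\max(|A|,|C|)$ and $\lambda:=|R|/(4N|B|)=n^{-o(1)}$. View $R$ as a bipartite graph on $A$ and $C$ with edges labelled by $B$; the labels at each vertex are distinct. Repeatedly delete vertices of degree less than $\lambda|B|$. At least half of the edges survive, so the surviving set $A_0\subseteq A$ has at least $\lambda N$ elements. Each $h_j$ maps a given point of $A_0$ into $A_0$ with probability at least $\lambda^2$. Hence $Y:=A_0\cap\operatorname{im}(w_2)$ has expected size at least $\lambda^{2s-1}N$. Given $w_2$, the expected number of $z\in Y$ with $h_1z\in Y$ is
\[\sum_{y\in C}\Prob(\gamma_{t_1}^{-1}y\in Y)^2\ge\frac{(\lambda|Y|)^2}{N}.\]
Each such $z$ gives a point $w_2^{-1}z$ in the domain of $f_0$. So this domain has expected size at least $\lambda^{4s}N$, as required.
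\end{proof}

We now pass from this random experiment to a single tuple. Suppose that $\cC_j$ has at most $n^{\kappa_j}$ parts, where $\kappa_j>0$ is rational. Let $\cG'\subseteq\cG$ be any internal event of probability $n^{-o(1)}$. The part $S_j$ containing $t_j$ has size less than $n^{-2\kappa_j}|B|$ with probability at most $n^{-\kappa_j}$. So we can fix the partitions, the sets defining them, and parts $S_j$ with
\begin{equation}\label{e:cells}
\dl(S_j)\ge\dl(B)-2\kappa_j,
\end{equation}
in such a way that $\cG'$ has conditional probability $n^{-o(1)}$. Let $E_1$ be a base containing $E$, $R$, and these data, and over which the conditioned event is definable. Write $\Pi:=(u_j,t_j,t_j')_{j\le s}$. By Fact~\ref{f:delta}(b), there is an outcome $(a_*,\Pi)$ in this event with
\[\dl(a_*\Pi/E_1)=\dl(A)+\sum_j\bigl(\dl(B)+2\dl(S_j)\bigr).\]
We call it a \defn{generic closed walk} in $\cG'$.

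Any point $z$ visited by this walk is interdefinable with $a_*$ over $E_1\Pi$, and lies in $A$ or $C$. Therefore
\begin{equation}\label{e:indep}
\begin{gathered}
\dl(z/E_1)=\dl(A),\qquad\dl(u_j/E_1)=\dl(B),\qquad\dl(t_j/E_1)=\dl(t_j'/E_1)=\dl(S_j),\\
\text{and $z$ and the $3s$ entries of $\Pi$ are jointly independent over $E_1$.}
\end{gathered}
\end{equation}

\section{Recognising an abelian group}\label{s:main}
\subsection{Commuting triangles}
A generic closed walk expresses that a long commutator is trivial. Going back to the last commutator which is not, we find a family of maps commuting with the given one.

Call a triangle $(a,d,b)$ over $E$ \defn{Latin} if the relation $y=\gamma_t(x)$ is Latin and $\dl(a/E)=\dl(d/E)=1$. A Latin triangle has $\dl(b/Ea)=\dl(d/Ea)=1$, and so is proper.

\begin{proposition}\label{p:commute}
Let $\tri$ be a proper local triangle over $E$, with maps $\gamma_t$. There are a base $E'\supseteq E$ and proper local triangles $\tri',\tri''$ over $E'$, the first again with maps $\gamma_t$, such that $V(\tri')=V(\tri'')\subseteq V(\tri)$ and:
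\begin{enumerate}[(i)]
\item every element of $D(\tri')\cup D(\tri'')$ is the restriction of an element of $\langle D(\tri)\rangle$;
\item every element of $D(\tri')$ commutes with every element of $D(\tri'')$;
\item if $\tri$ is Latin, then for each $x\in U(\tri')$ the set $\{\gamma_tx:t\in T(\tri')\}$ is invariant under $D(\tri'')$.
\end{enumerate}
\end{proposition}

Part (iii) is not automatic. Passing to a part $S_j$ lowers the dimension of the parameter, so $D(\tri')$ need not be transitive. We deal with this by making the innermost partition $\cC_1$ much finer than the others.

\begin{proof}
Write $\tri=(a^0,d^0,b^0)$, and take $R,A,B,C,v$ as in \S\ref{ss:closed}. Choose a rational $\kappa>0$ with $8v\kappa<\dl(b^0/Ea^0)$, and let $s$ and $\cF$ be given by Proposition~\ref{p:closed}. Put $\kappa_1:=4v\kappa$, and $\kappa_j:=\kappa$ for $j\ge2$. For $j\ge2$, obtain $\cC_j$ from Lemma~\ref{l:fine} applied to $\cF$ and $\kappa$. Obtain $\cC_1$ from the same lemma applied to $\kappa_1$ and to an $\cL$-definable family $\cF_1\supseteq\cF$, specified in Claim~\ref{c:latin} below. Thus $\cC_1$ is $n^{-2\kappa}$-fine for $\cF_1$.

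Let $\tau_j$ consist of $u_j$ and of the $u_i,t_i,t_i'$ with $i<j$. These are the parameters of the word $c_j(t)$ other than $t$. On the event $\cG$, we name some points of the walk. Put $a_s:=c_s(t_s)^{-1}a_*$, and recursively
\[a_j':=c_j(t_j)a_j,\qquad b_j:=\gamma_{t_j}a_j,\]
and, for $j\ge2$,
\[b_j':=q_jb_j=\gamma_{t_j}a_j',\qquad a_{j-1}:=c_{j-1}(t_{j-1})^{-1}\gamma_{u_j}^{-1}b_j.\]
By \eqref{e:words}, and since the walk is closed,
\begin{equation}\label{e:points}
a_s'=c_s(t_s')a_s,\qquad\gamma_{u_j}^{-1}b_j=a_{j-1}',\qquad\gamma_{u_j}^{-1}b_j'=c_{j-1}(t_{j-1}')a_{j-1}.
\end{equation}

\begin{claim}\label{c:latin}
If $\tri$ is Latin, then for suitable $\cF_1$ there is a generic closed walk with $a_jb_j'\perp_{E_1}\tau_j$ for all $j\ge2$.
\end{claim}
\begin{proof}
For $F\in\cF$, write $Fx:=\{\gamma_tx:t\in F\}$. Fix $j\ge2$. Let $Z_j$ be the set of $(x,y)\in A\times C$ such that, for each of the sets $F$ defining $\cC_j$,
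\[y\in Fx\iff S_j\subseteq F.\]
Since $\tri$ is Latin, $(a_j,b_j)\in Z_j$. We show that usually also $(a_j,b_j')\in Z_j$.

Write $q_j=W_mg_mW_{m-1}\cdots g_1W_0$, where $m=2^{j-2}$, each $g_i$ is $(\gamma_{t_1'}\gamma_{t_1}^{-1})^{\pm1}$, and the words $W_i$ involve neither $t_1$ nor $t_1'$. Put $P_i:=W_m\cdots W_i$. By \eqref{e:words}, $P_0$ freely reduces to the empty word. Let $z_i\in A$ be the point visited between the two letters of $g_i$ by the walk of $q_j$ from $b_j$. All our letters are bijections between $U(\tri)$ and $V(\tri)$. So there is a chain $b_j=y_0,y_1,\dots,y_m=b_j'$ in $V(\tri)$ with
\[\{y_{i-1},y_i\}=\{P_i\gamma_{t_1}z_i,\ P_i\gamma_{t_1'}z_i\}.\]
Hence if $(a_j,b_j')\notin Z_j$, then for some $i$ and some $F$ defining $\cC_j$, the pair $t_1,t_1'$ is separated by
\begin{equation}\label{e:wall}
\{t:P_i\gamma_tz\in Fx\},
\end{equation}
with $(x,z)=(a_j,z_i)$. Let $\cF_1$ contain all sets of the form \eqref{e:wall}, for all $i,j$, all $F\in\cF$, and all values of the parameters.

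Condition on $\tau_j$ and on the sets defining $\cC_j$. Then $t_j$ is uniform in $B$, and for fixed $\Pi$ the map $a_*\mapsto a_j$ is injective. So the probability that $\cG$ holds and $(a_j,t_j)$ takes a given value is at most $1/(|A||B|)$. The same bound holds for $(a_j,z_i)$, since $z_i$ determines $b_j$, and $(a_j,b_j)$ determines $t_j$. Now sum over $(x,z)\in A^2$ and average over $(t_1,t_1')$, which is independent of $F$ and of the parameters of $P_i$. There are at most $n^\kappa$ sets $F$, so
\[\Prob\bigl(\cG\text{ and }(a_j,b_j')\notin Z_j\bigr)\le2^sn^\kappa\cdot\frac{|A|^2}{|A||B|}\cdot n^{-2\kappa}=n^{-\kappa+o(1)}.\]

Distinct parts of $\cC_j$ give disjoint sets $Z_j$. So the expectation of $|Z_j|/|S_j|$ is at most $|A||C|/|B|=n^{1+o(1)}$. By Markov's inequality, outside an internal event of probability at most $\Prob(\cG)/2$ we have $|Z_j|\le n^{1+o(1)}|S_j|$ for every $j\ge2$.

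Remove all these exceptional events from $\cG$, and take a generic closed walk in what remains. The sets $Z_j$ are $E_1$-definable, so $\dl(a_jb_j'/E_1)\le1+\dl(S_j)$. On the other hand, $a_jb_j'$ and $a_jt_j$ are interdefinable over $E_1\tau_j$. So \eqref{e:indep} gives $\dl(a_jb_j'/E_1\tau_j)=1+\dl(S_j)$, which proves the claim.
\end{proof}

Fix a generic closed walk, as in the claim if $\tri$ is Latin, and with $\cF_1=\cF$ otherwise. In the next two paragraphs we omit the base $E_1$.

Each $(a_j,t_j,b_j)$ lies in $R$, so
\[\dl(t_j/a_jb_j)\le\dl(d^0/Ea^0b^0)=\dl(B)-\dl(b^0/Ea^0).\]
With \eqref{e:cells} and \eqref{e:indep}, this gives
\begin{equation}\label{e:proper}
\dl(b_j/a_j)=\dl(t_j/a_j)-\dl(t_j/a_jb_j)\ge\dl(b^0/Ea^0)-2\kappa_1>0.
\end{equation}
Call $j$ \emph{rigid} if $\dl(a_j'/a_j\tau_j)=0$. Since $a_j'$ is definable over $a_j\tau_jt_j$, which is independent from $t_j'$, an equivalent condition is $\dl(a_j'/a_j\tau_jt_j')=0$. So $s$ is rigid, by \eqref{e:points}. But $1$ is not, since $\dl(a_1'/a_1u_1)=\dl(b_1/a_1u_1)=\dl(b_1/a_1)>0$. Let $j\ge2$ be the least rigid index.

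We claim that $\dl(b_j/b_j')>0$. Otherwise \eqref{e:points} gives $\dl(a_{j-1}'/a_{j-1}\tau_{j-1}t_{j-1}'u_j)=0$. As $t_{j-1}'u_j$ is independent from $a_{j-1}\tau_{j-1}t_{j-1}$, the index $j-1$ would then be rigid.

Now drop the subscript $j$, and write $q_\tau$ for the word $q_j$ with parameter $\tau$. By Lemma~\ref{l:local}, extend $E_1$ to a base $E'$ over which $(a,a',b,b',t,\tau)$ is local, without changing the dimensions of its subtuples. Put
\[\tri':=(a,t,b)\text{ with maps }\gamma_t,\qquad\tri'':=(b',\tau,b)\text{ with maps }q_\tau^{-1}.\]
These are local triangles by \eqref{e:indep}. They are proper by \eqref{e:proper} and the previous paragraph. Moreover $V(\tri')=V(\tri'')=\mon(b/E')\subseteq V(\tri)$.

(i) We have $T(\tri')\subseteq T(\tri)$, and all entries of any $\sigma\in T(\tri'')$ lie in $T(\tri)$. The word $q_\sigma$ is a product of words $\gamma_p\gamma_{p'}^{-1}$, and so defines an element of $\langle D(\tri)\rangle$.

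(ii) Let $x\in U(\tri')$ and $\sigma\in T(\tri'')$. Since $a\perp_{E'}\tau$, we have $(x,\sigma)\in\mon(a\tau/E')$. So there is $x'$ with $(x,x',\sigma)\in\mon(aa'\tau/E')$. Rigidity gives $aa'\tau\perp_{E'}t$. The equation $q_\tau\gamma_ta=\gamma_ta'$ therefore implies
\[q_\sigma\gamma_px=\gamma_px'\quad\text{for all }p\in T(\tri').\]
It follows that $q_\sigma gy=gq_\sigma y$ for all $y\in V(\tri')$ and all $g=\gamma_p\gamma_{p'}^{-1}$ with $p,p'\in T(\tri')$, where we regard $g$ and $q_\sigma$ as permutations of $V(\tri)$. If $\sigma'\in T(\tri'')$ and $y':=q_{\sigma'}^{-1}q_\sigma y\in V(\tri')$, then
\[q_{\sigma'}gy'=gq_{\sigma'}y'=gq_\sigma y=q_\sigma gy.\]
Thus $g$ commutes with $q_{\sigma'}^{-1}q_\sigma$ on $V(\tri')$.

(iii) The set $\{\gamma_px:p\in T(\tri')\}$ is $\{y:(x,y)\in\mon(ab/E')\}$. Let $y$ belong to it, and let $\sigma,\sigma'\in T(\tri'')$. By \eqref{e:indep} we have $ab\perp_{E'}\tau$, so $(x,q_\sigma y)\in\mon(ab'/E')$. By Claim~\ref{c:latin} we have $ab'\perp_{E'}\tau$, so $(x,q_{\sigma'}^{-1}q_\sigma y)\in\mon(ab/E')$.
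\end{proof}

\subsection{The addition table}
\begin{proof}[Proof of Theorem~\ref{t:main}]
An infinite abelian group contains $\Z$ or arbitrarily large finite subgroups. So it has arbitrarily large finite subsets $S$ in which $g+h=k$ has at least $|S|^2/2$ solutions. By elementarity, (ii) excludes (i).

Suppose that (i) fails. An ultraproduct of counterexamples gives an infinite $n$ and internal sets of size at most $n$ whose product meets $Q$ in a set of dimension $2$. Take a point $(a,d,b)$ of this set with $\dl(adb/E)=2$, over a base $E$ containing these sets and the parameters of $Q$. Each co-ordinate has dimension at most $1$, and any two determine the third. So $(a,d,b)$ is a Latin triangle $\tri$ for the maps $\gamma_t$ defined by $Q(x,t,\gamma_tx)$. By Lemma~\ref{l:local}, we may take it to be local.

Apply Proposition~\ref{p:commute} to $\tri$ to get $\tri_1',\tri_1''$. Recursively, apply it to $\tri_i''$ to get $\tri_{i+1}',\tri_{i+1}''$. The sets $V_i:=V(\tri_i')=V(\tri_i'')$ decrease, so by saturation there is $y\in\bigcap_iV_i$. Let
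\[N:=\langle D(\tri_1'')\rangle\le\operatorname{Sym}(V_1),\qquad T:=T(\tri_1'),\]
and put $x:=\gamma_p^{-1}y$ for some $p\in T$.

We first find a group table in $Q$. For $g\in N$, the permutation $\tilde g:=\gamma_t^{-1}g\gamma_t$ of $U(\tri_1')$ does not depend on $t\in T$, by Proposition~\ref{p:commute}(ii). For $h\in N$, part (iii) gives $\beta(h)\in T$ with $\gamma_{\beta(h)}x=hy$, and this element is unique because $Q$ is Latin. Then
\begin{equation}\label{e:table}
\gamma_{\beta(h)}(\tilde gx)=g\gamma_{\beta(h)}x=ghy.
\end{equation}
If $gy=y$ then $\tilde gx=\gamma_p^{-1}gy=x$, so \eqref{e:table} gives $ghy=hy$ for all $h\in N$. Hence the stabiliser $N_y$ is normal in $N$. Each of $\tilde gx$ and $\beta(g)$ determines, and is determined by, $gy$. So
\[\alpha_1(g):=\tilde gx,\qquad\alpha_2(g):=\beta(g),\qquad\alpha_3(g):=gy\]
induce injections on $N/N_y$, and \eqref{e:table} says that $Q(\alpha_1(g),\alpha_2(h),\alpha_3(gh))$ holds.

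It remains to find an infinite abelian subgroup of $N/N_y$. By Lemma~\ref{l:infinite}, we can choose $g_j\in D(\tri_j')$ for $j\ge2$ so that the points $g_jy$ are distinct. By Proposition~\ref{p:commute}(i), we can extend $g_j$ successively to elements of
\[\langle D(\tri_{j-1}'')\rangle,\ \langle D(\tri_{j-2}'')\rangle,\ \dots,\ \langle D(\tri_1'')\rangle=N.\]
For $2\le i<j$, the extension of $g_i$ acts on $V_i$ as an element of $D(\tri_i')$, and that of $g_j$ as an element of $\langle D(\tri_i'')\rangle$. By part (ii) they commute on $V_i$, which contains $y$. So the images of the $g_j$ in $N/N_y$ are distinct and commute, and we let $\Gamma$ be the group they generate.
\end{proof}

\begin{question}
Does Theorem~\ref{t:main} hold in every distal structure?
\end{question}

\section{Nilpotence of analytic families}\label{s:nil}
For analytic maps and sets in weak general position, a generic closed walk gives an identity. We continue this identity to the diagonal and differentiate it.

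\begin{proof}[Proof of Theorem~\ref{t:nil}]
Let $M:=(\R;+,\cdot,<,F)$. This is an o-minimal structure in a countable language, so \S\ref{s:tri} applies. Enumerate the $\emptyset$-definable families of nowhere dense sets. If the theorem fails, take for each $i$ a counterexample for the first $i$ families, with $c=i$ and $\eta=1/i$. The ultraproduct gives an infinite $n$ and internal sets $A^\circ,B^\circ,C^\circ$ satisfying (i), and satisfying (ii) for all nowhere dense sets definable in $M^*$. The set of incidences has dimension $1+\dl(B^\circ)$.

Over a base $E$ containing these sets, choose an incidence $(a,t)$ with $\dl(at/E)=1+\dl(B^\circ)$, and put $b:=F(a,t)$. Then $a\perp_Et$. By (ii), the following holds over any base $E_1\supseteq E$:
\begin{itemize}
\item[($*$)] a point of $A^\circ$ of dimension greater than $1-\eps$, or a point of $B^\circ$ of dimension greater than $\dl(B^\circ)-\eps$, lies in no nowhere dense $\cL(E_1)$-definable set.
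\end{itemize}
By additivity of o-minimal dimension, $(a,t)$ is therefore \emph{generic}: it lies in the interior of every $\emptyset$-definable set of $M$ which contains it.

The fibres of the maps $F(\cdot,t)$ are discrete and definable, hence uniformly finite. Sort the points of $\Omega$ by their lexicographic position in their fibre, and take the interior of the class containing $(a,t)$. This is a $\emptyset$-definable open set $\Omega'$ on whose slices $F$ is injective. Let $\gamma_t$ be the restriction of $F(\cdot,t)$ to the slice of $\Omega'$ over $t$. Both $\gamma_t(x)$ and $\gamma_t^{-1}(y)$ are jointly analytic on open domains. Since $\dl(b/Et)=1\ge\dl(b/E)$, the triple $(a,t,b)$ is a triangle. By Lemma~\ref{l:local}, we may assume it is local.

Apply Proposition~\ref{p:closed} and Lemma~\ref{l:fine} with a rational $\kappa<\eps/2$, and take a generic closed walk $(a_*,\Pi)$ in $\cG$. By \eqref{e:cells}, \eqref{e:indep} and ($*$), the tuple $(a_*,\Pi)$ is generic in $\R^d\times(\R^m)^{3s}$.

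The word $k_s$ defines an analytic map on a $\emptyset$-definable open set $W\subseteq\R^d\times(\R^m)^{3s}$. Let $W_0$ be the connected component whose extension to $M^*$ contains $(a_*,\Pi)$. The equation $k_s(x)=x$ holds at this generic point, hence on an open subset of $W_0$. By analyticity it holds on all of $W_0$.

By locality, $W$ contains $\mon(a/E)\times\mon(t/E)^{3s}$. By saturation and cell decomposition, it contains $U_0\times T_0^{3s}$ for some $\cL(E)$-definable cells $U_0\ni a$ and $T_0\ni t$. This product is definably connected, and contains both $(a_*,\Pi)$ and $(a,t,\dots,t)$. So $W_0$ contains a point $(x_0,t_0,\dots,t_0)$, which by elementarity we may take to be real. Thus $k_s(x)=x$ on $U\times T^{3s}$ for some open box $U\times T\subseteq\Omega'$.

Now fix $t_j\in T$ and standard basis vectors $e_{i_j}\in\R^m$, and substitute $u_j=t_j$ and $t_j'=t_j+\sigma_je_{i_j}$ for small real $\sigma_j$. With
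\[y_j:=\gamma_{t_j}^{-1}\gamma_{t_j'}=\mathrm{id}+\sigma_jX_{t_j,i_j}+O(\sigma_j^2),\]
the recursion \eqref{e:words} becomes $k_1=y_1$ and $k_j=y_j^{-1}k_{j-1}y_jk_{j-1}^{-1}$. The coefficient of $\sigma_1\cdots\sigma_s$ in $k_s$ is therefore, up to sign,
\[[X_{t_s,i_s},[\dots[X_{t_2,i_2},X_{t_1,i_1}]\dots]].\]
All these brackets vanish on $U$. So $F$ is nilpotent on $U\times T$, contrary to assumption.
\end{proof}

\begin{lemma}\label{l:lie}
Suppose that $F$ is nilpotent on $U\times T$, with Lie algebra $\mathfrak g$, and that $\mathfrak g$ spans the tangent space at $x_0\in U$. Then $\mathfrak g$ is finite-dimensional. For any $t_0\in T$, near $(x_0,t_0)$ we have
\[F(x,t)=\psi(\phi(t)*x),\]
where $*$ is a transitive local action of a nilpotent Lie group $G$, the map $\phi$ is analytic with values in $G$, and $\psi:=F(\cdot,t_0)$.
\end{lemma}
\begin{proof}
Let $s$ be the class of $\mathfrak g$, and choose $Y_1,\dots,Y_d\in\mathfrak g$ spanning the tangent space at $x_0$. If $X\in\mathfrak g$ vanishes at $x_0$ to order exactly $r\ge1$, then some $[Y_i,X]$ vanishes there to order exactly $r-1$. Iterating gives a non-zero bracket of length $r+1$, so $r<s$. By analyticity, $\mathfrak g$ embeds in the space of $(s-1)$-jets at $x_0$.

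By Lie's theorems, $\mathfrak g$ integrates to a local action of a nilpotent Lie group $G$. Along the segment from $t_0$ to $t$, the maps $F(\cdot,t)^{-1}\circ\psi$ form the flow of a time-dependent vector field with values in $\mathfrak g$. Solving the corresponding differential equation in $G$ gives $\phi(t)^{-1}$.
\end{proof}

\begin{corollary}\label{c:ER}
Let $f$ be an analytic function on an open set $\Omega\subseteq\R^2$, definable in an o-minimal expansion of the real field, with $\partial_xf$ nowhere zero. Suppose that on no open box is $f(x,t)$ of the form $\psi(\alpha(x)+\beta(t))$ with $\psi,\alpha,\beta$ analytic. Then for every $\eps\in(0,1)$ there are $c,\eta>0$ such that
\[|f(A,B)|\ge c|A|^{1+\eta}\]
whenever $A\times B\subseteq\Omega$ is finite and $|A|^\eps\le|B|\le|A|^{1/\eps}$.
\end{corollary}
\begin{proof}
A non-zero nilpotent Lie algebra of vector fields on an interval has a non-zero central element. In a suitable local co-ordinate this element is $\partial_x$, whose centraliser is $\R\partial_x$. So by Lemma~\ref{l:lie}, $f$ is not nilpotent on any box.

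Put $C:=f(A,B)$ and $n:=\max(|A|,|C|)$. We may assume that $|A|$ is large and $n\le|A|^2$. The nowhere dense members of a definable family of subsets of $\R$ are uniformly finite. So Theorem~\ref{t:nil} applies with $\eps/4$ in place of $\eps$, and gives $|A|=O(n^{1-\eta})$.
\end{proof}

\begin{remark}
In higher dimension, nilpotence cannot be improved to commutativity. Let $F(x,t)_i:=x_i+P_i(x_1,\dots,x_{i-1},t)$ for arbitrary integer polynomials $P_i$. Take $B:=\{1,\dots,N\}^m$ and $A:=\prod_i\{1,\dots,N^{e_i}\}$, with $e_1,\dots,e_d$ increasing fast enough. Then $|F(A,B)|=O(|A|)$. A nowhere dense set from a fixed definable family contains only a proportion $O(1/N)$ of $A$ or of $B$, so condition (ii) of Theorem~\ref{t:nil} holds for small $\eps$.
\end{remark}

\begin{thebibliography}{ADHMS}
\bibitem[ACGZ]{ACGZ} M.~Aschenbrenner, A.~Chernikov, A.~Gehret and M.~Ziegler, \emph{Distality in valued fields and related structures}, Trans. Amer. Math. Soc. 375 (2022).
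\bibitem[ADHMS]{ADHMS} M.~Aschenbrenner, A.~Dolich, D.~Haskell, D.~Macpherson and S.~Starchenko, \emph{Vapnik-Chervonenkis density in some theories without the independence property, I}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[BB]{BB} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes-Szabó problems}, Ann. Sci. Éc. Norm. Supér. 54 (2021).
\bibitem[BDZ]{BDZ} M.~Bays, J.~Dobrowolski and T.~Zou, \emph{Elekes-Szabó for groups, and approximate subgroups in weak general position}, Discrete Anal. (2023).
\bibitem[BG]{BG} E.~Breuillard and B.~Green, \emph{Approximate groups III: the unitary case}, Turkish J. Math. 36 (2012).
\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
\bibitem[BS]{BS} J.~Baldwin and J.~Saxl, \emph{Logical stability in group theory}, J. Austral. Math. Soc. 21 (1976).
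\bibitem[BZ]{BZ} M.~Bays and T.~Zou, \emph{An asymmetric version of Elekes-Szabó via group actions}, arXiv preprint (2024).
\bibitem[CPS]{CPS} A.~Chernikov, Y.~Peterzil and S.~Starchenko, \emph{Model-theoretic Elekes-Szabó for stable and o-minimal hypergraphs}, Duke Math. J. 173 (2024).
\bibitem[CS]{CS} A.~Chernikov and S.~Starchenko, \emph{Regularity lemma for distal structures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[CW]{CW} B.~Chazelle and E.~Welzl, \emph{Quasi-optimal range searching in spaces of finite VC-dimension}, Discrete Comput. Geom. 4 (1989).
\bibitem[ES]{ES} G.~Elekes and E.~Szabó, \emph{How to find groups? (And how to use them in Erdős geometry?)}, Combinatorica 32 (2012).
\bibitem[Ha]{Ha} D.~Haussler, \emph{Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik-Chervonenkis dimension}, J. Combin. Theory Ser. A 69 (1995).
\bibitem[Hr]{Hr} E.~Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. 54 (2013).
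\bibitem[PS]{PS} L.~Pyber and E.~Szabó, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).
\bibitem[RT]{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012).
\bibitem[Si]{Si} P.~Simon, \emph{Distal and non-distal NIP theories}, Ann. Pure Appl. Logic 164 (2013).
\end{thebibliography}
\end{document}
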